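\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rmk}[prop]{Remark}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\e{\epsilon}
\def\mun{\hat\mu_{A_N}}
\def\Ka{\mathcal K}
\def\Ca{\mathcal C}
\def\Ea{\mathcal E}
\def\bY{\mathbf Y}
\def\bff{\mathbf f}
\def\one{\mathbf 1}
\def\tr{\operatorname{tr}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Spectrum of Heavy Tailed Random Matrices\\ down to the Eigenvalue Spacing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an $N\times N$ symmetric matrix whose upper triangular entries are i.i.d., with a regularly varying tail of index $\alpha\in]0,2[$. Ben Arous and Guionnet showed that its normalized spectral measure converges weakly to a law $\mu_\alpha$. Under their hypothesis alone, we prove that this convergence holds on every scale above the eigenvalue spacing. For any interval $I$ in a bounded set, the number of eigenvalues in $I$ is within a factor $1\pm\e$ of $N\mu_\alpha(I)$, except with probability $Ce^{-cN|I|}$. No value of $\alpha$ and no energy is excluded, and the entries may be discrete or asymmetric. Away from the origin, we also prove that the mean spectral measure converges on intervals whose length is any fixed fraction of the spacing.
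\end{abstract}

\section{Introduction}

This article determines the scales on which the eigenvalues of a heavy tailed symmetric matrix follow their limiting distribution. Take i.i.d.\ real random variables $(x_{ij})_{1\le i\le j}$ with law $P$, put $x_{ji}=x_{ij}$, and suppose that
\begin{equation}\label{tail}
\P(|x_{ij}|\ge u)=L(u)\,u^{-\alpha}
\end{equation}
for some $\alpha\in]0,2[$ and some slowly varying function $L$. Set
$$a_N=\inf\{u:\P(|x_{ij}|\ge u)\le 1/N\},\qquad A_N=a_N^{-1}(x_{ij})_{1\le i,j\le N},$$
and write $\mun$ for the empirical measure of the eigenvalues of $A_N$. Following a prediction of Cizeau and Bouchaud \cite{CB}, Ben Arous and Guionnet \cite[Theorem 1.1]{BAG} proved that $\mun$ converges weakly, in mean and in probability, to a probability measure $\mu_\alpha$ depending only on $\alpha$. That theorem counts eigenvalues in fixed intervals. Our main result lets the interval shrink at any speed.

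\begin{theo}\label{main}
Suppose that \eqref{tail} holds with $\alpha\in]0,2[$. For all $R,\e>0$ there are $c=c(\alpha,R,\e)>0$ and $C=C(P,R,\e)$ such that, for every $N$ and every interval $I\subset[-R,R]$,
\begin{equation}\label{locallaw}
\P\big(|\mun(I)-\mu_\alpha(I)|>\e\,\mu_\alpha(I)\big)\le Ce^{-cN|I|}.
\end{equation}
Moreover, let $\ell_N\in]0,R]$, and let $I$ range over the intervals of $[-R,R]$ with $|I|\ge\ell_N$.
\begin{enumerate}
\item $\sup_I\E\big|\mun(I)/\mu_\alpha(I)-1\big|\to0$ if and only if $N\ell_N\to\infty$.
\item If $N\ell_N/\log N\to\infty$, then $\sup_I\big|\mun(I)/\mu_\alpha(I)-1\big|\to0$ almost surely.
\end{enumerate}
\end{theo}

\begin{rmk}\label{sharp}
The exponent $N|I|$ in \eqref{locallaw} cannot be replaced by a superlinear function of $N|I|$. Under \eqref{tail} alone, the restriction to a bounded set of energies cannot be removed either. Both facts are checked at the end of Section \ref{proofs}.
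\end{rmk}

Let us compare Theorem \ref{main} with earlier work. Almost sure convergence on fixed intervals is due to Belinschi, Dembo and Guionnet \cite{BDG}; see also \cite{BCC}. The closest result to \eqref{locallaw} is that of Bordenave and Guionnet \cite[Theorem 1.1]{BG13}. It concerns symmetric stable entries, energies away from a finite set containing $0$, and intervals of length at least $CN^{-\varrho}(\log N)^2$. There $\varrho\le1/2$, with $\varrho=\alpha/(2+3\alpha)$ for $\alpha\le1$, and the exceptional probability is $2e^{-cN|I|^2}$. Small energies were studied in \cite{BG17}.

Aggarwal, Lopatto and Yau \cite{ALY} obtained complete delocalization and GOE statistics for entries that are symmetric finite variance perturbations of a stable law. Their results hold for $1<\alpha<2$ at nonzero energies, and for almost every $\alpha$ at small energies. They point out that, in these delocalized regimes, their comparison with a Gaussian perturbation also leads to a local law on scales close to $1/N$. For $\alpha<1$, however, there is a localized phase as well \cite{BG13,ABL}. Theorem \ref{main} covers both phases and the transition between them. It is the heavy tailed counterpart of the local semicircle law of Erd\H os, Schlein and Yau \cite{ESY}.

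We deduce Theorem \ref{main} from an estimate on the Stieltjes transforms
$$m_N(z)=\int\frac{d\mun(x)}{x-z},\qquad m_\alpha(z)=\int\frac{d\mu_\alpha(x)}{x-z}.$$

\begin{theo}\label{main2}
Assume \eqref{tail}. The measure $\mu_\alpha$ has a smooth, strictly positive density $\rho_\alpha$ on $\R$. For all $R,\e>0$ there are $c=c(\alpha,R,\e)>0$ and $C=C(P,R,\e)$ such that, for all $N$, $|E|\le R$ and $0<\eta\le1$,
$$\P\big(|m_N(E+i\eta)-m_\alpha(E+i\eta)|>\e\big)\le Ce^{-cN\eta}.$$
\end{theo}

When $N|I|$ stays bounded, there is no law of large numbers, but the convergence of the mean still makes sense. For Hermitian Wigner matrices with smooth entries this question was studied in \cite{MS}, by means of universality. In our setting it can be answered without identifying the local statistics.

\begin{theo}\label{main3}
Assume \eqref{tail}. For all $R>1$ and $\ell>0$,
$$\lim_{N\to\infty}\ \sup_I\Big|\frac{\E[\mun(I)]}{\mu_\alpha(I)}-1\Big|=0,$$
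where $I$ ranges over the intervals contained in $\{1/R\le|x|\le R\}$ with $|I|\ge\ell/N$.
\end{theo}

\begin{rmk}
Our proof of Theorem \ref{main3} does not work at the origin. There we obtain the convergence of the mean only for $N|I|\to\infty$, from Theorem \ref{main}.
\end{rmk}

As in \cite{BAG}, we use the Schur complement formula and follow the average of the power $\alpha/2$ of the diagonal entries of the resolvent. Section \ref{prelim} collects elementary estimates. Section \ref{limit} shows that the limiting equation has a unique solution up to the real axis.

In Section \ref{row} we compute the expectation of a diagonal entry of the resolvent over its own row. This is the main difficulty. In the localized phase these entries are not uniformly integrable, so that convergence in law is not enough. We need a local limit theorem for a quadratic form in variables that may be discrete. The Fourier estimate behind it is proved in the Appendix, by a dichotomy on the rank in the spirit of the quadratic Littlewood--Offord theory \cite{KS}.

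Section \ref{proofs} turns this one-row computation into an exponential bound. The argument is related to Stein's method for concentration \cite{Cha,GG}, and it is followed by an induction on dyadic scales, as is usual for local laws. Section \ref{mean} proves Theorem \ref{main3}.

\section{Centering and resolvent estimates}\label{prelim}

We write $\xi=x_{11}/a_N$ and $z=E+i\eta$, and we denote by $\one$ the vector with all coordinates equal to $1$. We fix the exponents
$$\beta=\frac\alpha2,\qquad p=1+\beta,\qquad \gamma=\frac{3+\beta}4,\qquad\text{so that}\quad \max(1,\alpha)<p<2\gamma<2.$$
Regular variation and Karamata's theorem \cite{BGT} give
\begin{equation}\label{moments}
N\P(|\xi|\ge u)\to u^{-\alpha}\ \text{ locally uniformly in }u>0,\qquad N\E[\min(1,|\xi|^p)]\le C.
\end{equation}
Let $b_N=\E[\xi1_{|\xi|\le1}]$. By Jensen's inequality $|b_N|^p\le C/N$, so \eqref{moments} also holds for $\xi-b_N$. We will mostly work with the rank one perturbation
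$$H=A_N-b_N\one\one^T.$$

For $\Im g\ge0$ put $\bff(g)=((-ig)^\beta,(-ig)^\gamma,-ig)$, with principal powers. If $G$ is a matrix of size at most $N$ with diagonal in the closed upper half plane, set
$$\bY(G)=(Y_\beta,Y_\gamma,Y_1)=\frac1N\sum_j\bff(G_{jj}).$$
Then $\Re Y_1=N^{-1}\sum_j\Im G_{jj}$ and $\Re Y_s\ge\cos(\pi s/2)N^{-1}\sum_j|G_{jj}|^s$. The number $Y_\beta$ belongs to the cone $\Ka=\{re^{i\theta}:r\ge0,\ |\theta|\le\pi\beta/2\}$. For $K\ge1$ we introduce the compact set
$$\Ca_K=\{u=(u_\beta,u_\gamma,u_1)\in\C^3:\ u_\beta\in\Ka,\ |u_\beta|\ge1/K,\ |u|\le K\}.$$
We call $G$ \emph{$\delta$-regular} if $\delta\le|G_{jj}|\le1/\delta$ for at least $\delta N$ indices $j$.

The resolvent $G=(B-z)^{-1}$ of a real symmetric matrix satisfies Ward's identity
\begin{equation}\label{ward}
\Im(v^TGv)=\eta|Gv|^2\quad(v\text{ real}),\qquad\text{so that}\quad \|G\|_{HS}^2=N\eta^{-1}\Re Y_1 .
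\end{equation}
Smaller matrices are padded with zeros when we compare them with larger ones. If $G$ and $\tilde G$ have norm at most $1/\eta$ and differ by rank $k$, their difference has trace norm at most $2k/\eta$. Since $\zeta\mapsto\zeta^s$ is $s$-H\"older on the right half plane, this gives
\begin{equation}\label{rank}
|Y_s(G)-Y_s(\tilde G)|\le C\Big(\frac k{N\eta}\Big)^s,\qquad s\in\{\beta,\gamma,1\}.
\end{equation}

\begin{lem}\label{harnack}
\begin{enumerate}
\item If $\bY(G)\in\Ca_K$, then $G$ is $\delta$-regular for some $\delta=\delta(\alpha,K)>0$.
\item Let $G(z)$ be the resolvent of a real symmetric matrix, and let $\eta\le\eta'\le D\eta$. If $\bY(G(E+i\eta'))\in\Ca_K$, then $\bY(G(E+i\eta))\in\Ca_{K'}$ for some $K'=K'(\alpha,K,D)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $J=\{j:h\le|G_{jj}|\le1/h\}$. Then
$$K^{-1}\le N^{-1}\sum_j|G_{jj}|^\beta\le h^\beta+h^{\gamma-\beta}K/\cos(\pi\gamma/2)+h^{-\beta}|J|/N,$$
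and the first point follows by taking $h$ small.

For the second point, the functions $\Re Y_s(G(z))$ are positive and harmonic. By Harnack's inequality they vary by a factor at most $D$ between $E+i\eta$ and $E+i\eta'$. This controls $|Y_\beta|$ and $|Y_\gamma|$ from above and below. Finally, $|\partial_zY_1|\le\Re Y_1/\Im z$, which bounds $|Y_1|$.
\end{proof}

\begin{lem}\label{offdiag}
Let $G$ be a deterministic complex symmetric matrix of size $n\le N$. Let $X_1,\dots,X_n$ be real and i.i.d., with $N|\E X_1|+N\E X_1^2\le\lambda$. Then
$$\E\Big|\sum_{j\ne k}X_jX_kG_{jk}\Big|\le C(\lambda+\lambda^2)\frac{\|G\|_{HS}}N.$$
\end{lem}

\begin{proof}
Let $G^\circ$ be the off-diagonal part of $G$, and write $X=a\one+\tilde X$ with $a=\E X_1$. The $L^2$ norms of $\tilde X^TG^\circ\tilde X$, $a\one^TG^\circ\tilde X$ and $a^2\one^TG^\circ\one$ are at most $\|G\|_{HS}/N$ times $\sqrt2\lambda$, $\lambda^{3/2}$ and $\lambda^2$ respectively.
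\end{proof}

\section{The limiting equation up to the real axis}\label{limit}

For $\Im z\ge0$, $\Re w>0$ and $s>0$, define
$$\Phi_s(z,w)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}\exp\{itz-\Gamma(1-\beta)t^\beta w\}\,dt,\qquad\mathbf\Phi=(\Phi_\beta,\Phi_\gamma,\Phi_1).$$
These functions are continuous, holomorphic in $w$, and smooth in $(z,w)$ for real $z$. Up to normalization, $w=\Phi_\beta(z,w)$ is the equation found in \cite{BAG}. We study it with the Schwarz lemma, as is done for subordination functions in \cite{BB}.

\begin{prop}\label{fixed}
For $\Im z\ge0$, the equation $w=\Phi_\beta(z,w)$ has exactly one solution $y(z)$ in $\Ka\setminus\{0\}$. The function $y$ is continuous on the closed upper half plane. The function $E\mapsto\Re\Phi_1(E,y(E))$ is smooth and strictly positive on $\R$.
\end{prop}

\begin{proof}
Write $w\in\Ka$ as $a(-i)^\beta+b\,i^\beta$ with $a,b\ge0$. Let $T,T'$ be independent positive stable variables with Laplace transform $\exp\{-\Gamma(1-\beta)\zeta^\beta\}$, and put $S_w=a^{1/\beta}T-b^{1/\beta}T'$. Then $\E e^{itS_w}=\exp\{-\Gamma(1-\beta)t^\beta w\}$ for $t>0$. The identity
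\begin{equation}\label{gamma}
\zeta^{-s}=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-t\zeta}dt,\qquad\Re\zeta>0,
\end{equation}
therefore gives, for $\Im z>0$,
\begin{equation}\label{stable}
\Phi_\beta(z,w)=\E\big[(-i(z+S_w))^{-\beta}\big]\in\Ka.
\end{equation}
For $w\neq0$ this extends to real $z$, because $S_w$ has a bounded density.

The definition of $\Phi_\beta$ gives $|\Phi_\beta(z,w)|\le C/|w|$ on $\Ka\setminus\{0\}$, so the solutions are uniformly bounded. By \eqref{stable}, $\Re\Phi_\beta(z,w)\ge\cos(\pi\beta/2)\E|z+S_w|^{-\beta}$, so they also stay away from $0$ when $z$ is bounded. If $\eta>0$, the right side of \eqref{stable} maps $\Ka$ continuously into $\{w\in\Ka:0<|w|\le\eta^{-\beta}\}$, and Brouwer's theorem provides a solution. For real $z$ we take a limit point of such solutions.

Every solution is interior to $\Ka$. This is clear from \eqref{stable} if $\eta>0$. If $z$ is real and $b=0$, then $z+S_w>0$ with positive probability. The coefficient of $i^\beta$ in $\Phi_\beta(z,w)$ is then positive, so $w$ is not a solution. The case $a=0$ is symmetric.

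By the open mapping theorem, $\Phi_\beta(z,\cdot)$ maps the interior of $\Ka$, which is conformally a disc, into itself. It is not the identity, since it vanishes at infinity. By the Schwarz lemma, it has only one fixed point, and its derivative there differs from $1$. Continuity of $y$ follows from uniqueness and compactness, and smoothness on $\R$ from the implicit function theorem.

Finally, by Fourier inversion, $\pi^{-1}\Re\Phi_1(E,y(E))$ is the density of $S_{y(E)}$ at $-E$. It is positive because $a,b>0$ and the density of $T$ is positive on $]0,\infty[$.
\end{proof}

We put $\mathbf y(z)=\mathbf\Phi(z,y(z))$. It is the only $u\in\C^3$ with $u_\beta\in\Ka\setminus\{0\}$ such that $u=\mathbf\Phi(z,u_\beta)$.

\section{Averaging over one row}\label{row}

Let $G=(H-z)^{-1}$. Let $G'$ be the resolvent of the minor obtained by deleting the first row and column, and let $\E_1$ be the conditional expectation given this minor.

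\begin{prop}\label{onerow}
For all $K\ge1$ and $\e>0$ there is $M_0$ such that, if $M_0/N\le\eta\le1$ and $\bY(G')\in\Ca_K$, then
$$\big|\E_1\bff(G_{11})-\mathbf\Phi(z,Y_\beta(G'))\big|\le\e.$$
\end{prop}

\begin{proof}
All limits below are taken as $N\eta\to\infty$, which forces $N\to\infty$. They are uniform in $z$ and in the minor. Let $X=(H_{1j})_{j\ge2}$ and $F(t)=\E_1e^{itX^TG'X}$. The Schur complement formula reads $G_{11}=-(z-H_{11}+X^TG'X)^{-1}$, so by \eqref{gamma}
$$\E_1(-iG_{11})^s=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{itz}\,\E[e^{-itH_{11}}]\,F(t)\,dt.$$
By Lemma \ref{harnack} and Theorem \ref{decay} of the Appendix, $|F(t)|\le Ct^{-2}$ for $3\le t\le N\log^2N$. Larger values of $t$ contribute $o(1)$, since $|e^{itz}|\le e^{-t/N}$. Thus the range $t\ge T$ contributes at most $C/T+o(1)$. The same range is uniformly negligible in $\Phi_s(z,Y_\beta(G'))$ as $T\to\infty$, because $\Re Y_\beta(G')$ is bounded below. Since $H_{11}\to0$ in probability, it remains to show that, for fixed $T$,
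\begin{equation}\label{fixedt}
\sup_{0\le t\le T}\big|F(t)-\exp\{-\Gamma(1-\beta)t^\beta Y_\beta(G')\}\big|\to0.
\end{equation}

We first discard the off-diagonal terms. Write $X_j=\xi_j-b_N$ and fix $D\ge1$. Outside an event of probability at most $D^{-\alpha}+o(1)$, we may replace every $X_j$ by $\xi_j1_{|\xi_j|\le D}-b_N$. By \eqref{moments}, Lemma \ref{offdiag} applies to these variables with $\lambda=C(D)$. By \eqref{ward}, $\|G'\|_{HS}/N\le(K/N\eta)^{1/2}$. As $D$ is arbitrary, $\sum_{j\ne k}X_jX_kG'_{jk}\to0$ in probability. Both $X^TG'X$ and its diagonal part lie in the closed upper half plane, so
$$F(t)=\prod_j\Big(1-\frac{h_N(-itG'_{jj})}N\Big)+o(1),\qquad h_N(\zeta)=N\E\big[1-e^{-\zeta(\xi-b_N)^2}\big].$$

On $\{\Re\zeta\ge0\}$ we have $\Re h_N\ge0$. By \eqref{moments}, we also have $|h_N(\zeta)|\le C(1+|\zeta|)^{p/2}$ and, uniformly on compact sets,
$$h_N(\zeta)\to\int_0^\infty(1-e^{-\zeta u})\beta u^{-\beta-1}du=\Gamma(1-\beta)\zeta^\beta.$$
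The average of $|G'_{jj}|^\gamma$ is bounded and $\gamma>p/2>\beta$. By uniform integrability,
$$N^{-1}\sum_jh_N(-itG'_{jj})=\Gamma(1-\beta)t^\beta Y_\beta(G')+o(1).$$
Since $|G'_{jj}|\le N$, we also have $N^{-2}\sum_j|h_N(-itG'_{jj})|^2=O(N^{p/2-1})$. We may therefore replace each factor $1-h_N/N$ by $e^{-h_N/N}$, which proves \eqref{fixedt}.
\end{proof}

\section{Concentration. Proofs of Theorems \ref{main} and \ref{main2}}\label{proofs}

We keep the notation of Section \ref{row}. From $G-G'=Ge_1e_1^TG/G_{11}$ and \eqref{ward} we get
\begin{equation}\label{increment}
\frac1N\sum_{j=1}^N|G_{jj}-G'_{jj}|=\frac1{N\eta}\,\frac{\Im G_{11}}{|G_{11}|}.
\end{equation}
Inserted in a martingale inequality, this would give the exponent $N\eta^2$. Exchangeability gives $N\eta$ instead.

\begin{lem}\label{conc}
For all $K\ge1$ and $R,\e>0$ there are $c=c(\alpha,K,R,\e)>0$ and $C$ such that, for $|E|\le R$ and $0<\eta\le1$,
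$$\P\big(\bY(G)\in\Ca_K,\ |\bY(G)-\mathbf y(z)|\ge\e\big)\le Ce^{-cN\eta}.$$
\end{lem}

\begin{proof}
Put $M=N\eta$. By adjusting $C$, we may assume that $M$ is large. By Proposition \ref{fixed} and compactness, there is $\Delta>0$, independent of $z$, such that $|\mathbf\Phi(z,u_\beta)-u|\ge\Delta$ for all $u\in\Ca_K$ with $|u-\mathbf y(z)|\ge\e$. Choose $0<r\le\min(\Delta/8,1/(4K))$ so that, uniformly in such $z$ and $u$,
$$|\mathbf\Phi(z,w)-\mathbf\Phi(z,u_\beta)|\le\Delta/4\quad\text{whenever }w\in\Ka,\ |w-u_\beta|\le2r.$$
By a covering argument, it suffices to bound $\P(|\bY(G)-u|\le r/4)$ for one such $u$. Let $\varphi$ be a real linear form of norm one on $\C^3$ with $\varphi(\mathbf\Phi(z,u_\beta)-u)\ge\Delta$.

Replace each component $(-ig)^s$ of $\bff$ by $(\tau-ig)^s-\tau^s$, and call the result $\tilde\bff$. We fix $\tau>0$ so that $|\tilde\bff-\bff|\le r/4$. The function $\tilde\bff$ vanishes at $0$ and is Lipschitz, say with constant $\Lambda$. Its last component is still $-ig$. Put
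$$U=N^{-1}\sum_j\tilde\bff(G_{jj}),\qquad U'=N^{-1}\sum_j\tilde\bff(G'_{jj}),\qquad Z=\varphi(\tilde\bff(G_{11})-u)-4r.$$
If $|U'-u|\le r$, then $|\bY(G')-u|\le2r$ and $\bY(G')\in\Ca_{2K}$. Proposition \ref{onerow}, applied with error $\Delta/8$, then gives
$$\E_1Z\ge\Delta-\Delta/4-\Delta/8-r/4-4r\ge0.$$

Let $W(x)=\exp\{\theta M(r-|x-u|)_+\}-1$, where $0<\theta\le1/\Lambda$. We have just shown that $\E[ZW(U')]\ge0$. On the other hand, the law of $H$ is invariant under permutations of the indices, so
$$\E[ZW(U)]=\E[(\varphi(U-u)-4r)W(U)]\le-3r\,\E W(U).$$
Subtracting, we obtain
\begin{equation}\label{stein}
3r\,\E W(U)\le\E\big[|Z|\,|W(U)-W(U')|\big].
\end{equation}
By \eqref{increment}, $|U-U'|\le\Lambda\Im G_{11}/(M|G_{11}|)\le r$. Hence
$$|W(U)-W(U')|\le2\theta\Lambda\frac{\Im G_{11}}{|G_{11}|}(1+W(U))1_{|U-u|\le2r}.$$
Since $|Z|\le\Lambda|G_{11}|+K+1$, the right side of \eqref{stein} is at most
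$$2\theta\Lambda\,\E\big[(\Lambda\Im G_{11}+K+1)(1+W(U))1_{|U-u|\le2r}\big].$$
By exchangeability again, we may replace $\Im G_{11}$ here by $N^{-1}\sum_j\Im G_{jj}$, which is at most $K+1$ when $|U-u|\le2r$. For $\theta$ small in terms of $r,\Lambda,K$, this yields $3r\E W(U)\le r(1+\E W(U))$, that is, $\E W(U)\le1/2$. Markov's inequality now gives
$$\P(|\bY(G)-u|\le r/4)\le\P(|U-u|\le r/2)\le2e^{-\theta rM/2}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Write $\bY(z)=\bY((H-z)^{-1})$. We may assume that $N\eta$ is large. We may also take $\e$ so small that $|\bY(z)-\mathbf y(z)|<\e$ implies $\bY(z)\in\Ca_{K_0}$ for $|E|\le R$ and $\eta\le1$, where $K_0=K_0(\alpha,R)$.

Suppose first that $1/2<\eta\le1$. Then $|G_{jj}|\le2$, so $\bY(z)$ is bounded and $|Y_\beta|\ge\frac12\cos(\pi\beta/2)\Re Y_1$. By the convergence of $\E[\mun]$ and \eqref{rank}, $\E\Re Y_1\ge c(\alpha,R)>0$ for large $N$. Changing one row and the corresponding column changes $Y_1$ by $O(1/N)$. The Azuma--Hoeffding inequality therefore gives $\P(\bY(z)\notin\Ca_K)\le Ce^{-cN}$ for some $K=K(\alpha,R)$.

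Increase $K$ so that, by Lemma \ref{harnack}, $\bY(E+2i\eta)\in\Ca_{K_0}$ implies $\bY(E+i\eta)\in\Ca_K$. For general $\eta$, consider the points $z_l=E+i2^l\eta$ with $l\ge0$ and $2^l\eta\le1$. Suppose that $\bY\in\Ca_K$ at the highest of them. If $l$ is the largest index such that $|\bY(z_l)-\mathbf y(z_l)|\ge\e$, then $\bY(z_l)\in\Ca_K$. Lemma \ref{conc} thus shows that
\begin{equation}\label{Ylaw}
\P(|\bY(z)-\mathbf y(z)|\ge\e)\le Ce^{-cN}+\sum_{l\ge0}Ce^{-c2^lN\eta}\le C'e^{-cN\eta}.
\end{equation}

By \eqref{rank}, $m_N(z)=iY_1(z)+O(1/(N\eta))$. Taking $z$ fixed and using \cite[Theorem 1.1]{BAG}, we identify $m_\alpha(z)=i\Phi_1(z,y(z))$. The estimate of the theorem is now \eqref{Ylaw}. By Proposition \ref{fixed}, $m_\alpha$ extends continuously to $\R$, and $\mu_\alpha$ has the smooth positive density $\rho_\alpha(E)=\pi^{-1}\Re\Phi_1(E,y(E))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
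Let $a<b$ be the endpoints of $I$. For any probability measure $\nu$ with Stieltjes transform $m_\nu$,
\begin{equation}\label{smoothing}
\Big|\nu(I)-\frac1\pi\int_a^b\Im m_\nu(E+i\eta)\,dE\Big|\le C\eta\big(|m_\nu(a+i\eta)|+|m_\nu(b+i\eta)|\big).
\end{equation}
To see this, integrate against $\nu(dx)$ the estimate
$$\frac\pi2\operatorname{sign}(u)-\arctan u=\frac u{1+u^2}+O\Big(\frac1{1+u^2}\Big)$$
at $u=(x-a)/\eta$ and at $u=(x-b)/\eta$.

Take $\eta=\theta|I|$ with $\theta$ small. Choose a grid of $O(\theta^{-2})$ points of $[a,b]+i\eta$, containing the endpoints and of mesh at most $\theta\eta$. By Theorem \ref{main2}, $|m_N-m_\alpha|\le\theta$ on the grid, except with probability $Ce^{-cN|I|}$. Harnack's inequality then gives $|\Im m_N-\Im m_\alpha|\le C(\alpha,R)\theta$ on the whole segment. By \eqref{smoothing}, $|\mun(I)-\mu_\alpha(I)|\le C(\alpha,R)\theta|I|$. Since $\rho_\alpha$ is bounded below on $[-R,R]$, this proves \eqref{locallaw}.

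Next, let $C_1=1+2\sup_{[-R-1,R+1]}\rho_\alpha$ and $C_1N|I|\le k\le N$. Applying \eqref{locallaw} to an interval of length $k/(C_1N)$ containing $I$, we get $\P(N\mun(I)\ge k)\le Ce^{-ck}$. Consequently
\begin{equation}\label{wegner}
\E[(N\mun(I))^2]\le C(1+N|I|)^2.
\end{equation}
Together with \eqref{locallaw}, this proves the convergence in the first item when $N\ell_N\to\infty$. Conversely, suppose that $N\ell_N$ is bounded along a subsequence. For a large fixed integer $k$, there are then admissible intervals with $N\mu_\alpha(I)=k+\frac12$. For them the relative error is surely at least $1/(2k+1)$.

For the second item, divide $[-R,R]$ into $O(N)$ cells of length between $\e\ell_N/2$ and $\e\ell_N$. By \eqref{locallaw} and the Borel--Cantelli lemma, almost surely every cell has relative error at most $\e$ for large $N$. Each admissible $I$ lies between two unions of cells that differ by at most two cells. Its relative error is therefore at most $C(\alpha,R)\e$.
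\end{proof}

\begin{proof}[Proof of Remark \ref{sharp}]
For fixed $\theta\in]0,1[$, all entries of $A_N$ have modulus at most $\theta$ with probability at least $e^{-C(\theta)N}$. Condition on this event and subtract the conditional mean, which has rank at most one. The mean spectral measure of the resulting matrix has second moment $O(\theta^{2-p})$. Taking $\theta$ small, we find $\P(\mun([1,2])<\frac12\mu_\alpha([1,2]))\ge e^{-CN}$ for large $N$. This is the first claim.

For the second, take $L(u)=e^{-\sqrt{\log u}}$ for $u\ge1$, and $E_N=N^{1/(2\alpha)}$. Then $q=\P(|\xi|\ge E_N)=o(N^{-3/2})$. Removing the entries of modulus at least $E_N$ and centering is a perturbation of mean rank $O(1+N^2q)$. By Karamata's theorem, the remaining matrix $B$ satisfies $\E\tr B^2=O(N^2E_N^2q)$. Hence $A_N$ has on average $o(\sqrt N)$ eigenvalues in $[E_N,2E_N]$. But $N\mu_\alpha([E_N,2E_N])$ is of order $\sqrt N$, since $\rho_\alpha(x)$ is of order $|x|^{-1-\alpha}$ at infinity \cite[Theorem 1.6]{BAG}.
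\end{proof}

\section{The mean spectral measure. Proof of Theorem \ref{main3}}\label{mean}

The idea is the following. Conditioning one row to contain a single significant entry $x$, in column $j$, has almost no effect on symmetric statistics. At an energy $E\ne0$, such a row acts as a potential $x^2/E$ at the site $j$. By analytic continuation, imaginary potentials have no effect either, much as Cauchy potentials become imaginary ones in Lloyd's model \cite{Lloyd}. Finally, many imaginary potentials remove the dependence on $N\eta$.

In this section $E_N\to E\ne0$ and $z=E_N+i\eta$, where $\eta=\eta_0/N$ and $\eta_0>0$ is fixed. We also fix $\e>0$ and an integer $k\ge1$, and we let $\Pi_k$ be the projection on the first $k$ coordinates. For $n=N-d$, with $d\ge0$ fixed, $A^{[n]}=(A_{jl})$ denotes the upper left $n\times n$ corner of $A_N$, and
$$G^{[n]}=(A^{[n]}-i\e\Pi_k-z)^{-1}.$$
We write $O_\P$ and $o_\P$ for bounds in probability as $N\to\infty$. The matrix $G=G^{[n]}$ is symmetric and satisfies
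\begin{equation}\label{ward2}
\Im(v^TGv)=\eta|Gv|^2+\e|\Pi_kGv|^2\qquad(v\text{ real}).
\end{equation}
Apply \eqref{Ylaw} at $E_N+iM/N$ with $M$ large, then Lemma \ref{harnack} and \eqref{rank}. This shows that $\bY(G)=O_\P(1)$, and hence $\|G\|_{HS}=O_\P(N)$.

Let $X$ have real i.i.d.\ coordinates, independent of $G$, with $N(|\E X_1|+\E X_1^2+\E|X_1|^{2\gamma})\le\lambda$. For any deterministic real vector $v$,
\begin{equation}\label{forms}
X^TGX=O_\P(\lambda+\lambda^2),\qquad|v^TGX|^2=O_\P(\lambda+\lambda^2)\,|v^TGv|.
\end{equation}
The first bound follows from Lemma \ref{offdiag} and from $|\sum_jX_j^2G_{jj}|^\gamma\le\sum_j|X_j|^{2\gamma}|G_{jj}|^\gamma$. The second follows from \eqref{ward2}, since $\E[|v^TGX|^2\mid G]\le(\lambda+\lambda^2)|Gv|^2/N$.

Put $\tau=(\log N)^{-1/2}$. By \eqref{moments}, $N\P(|\xi|>\tau)\le C\tau^{-p}=o(\log N)$.

\begin{lem}\label{plant}
Let $\Ea_l$ be the event that the unordered list of those $|A_{lj}|$, $j\le n$, $j\ne l$, which exceed $\tau$ belongs to a given measurable set. Assume that $q=\P(\Ea_n)\ge N^{-1/4}$. If $\Psi$ is a function of $A^{[n]}$, bounded by $1$ and invariant under permutations of the indices $k+1,\dots,n$, then
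$$|\E[\Psi\mid\Ea_n]-\E\Psi|\le CN^{-1/5}.$$
\end{lem}

\begin{proof}
By exchangeability, $\E[\Psi\mid\Ea_n]=\E[\Psi D]$, where $D=((n-k)q)^{-1}\sum_{l>k}1_{\Ea_l}$ has mean one. Setting $A_{ll'}$ to zero makes $\Ea_l$ and $\Ea_{l'}$ independent, and changes them with probability at most $\P(|\xi|>\tau)$. Hence $\operatorname{Var}D\le C\log N/(Nq^2)$.
\end{proof}

Let $W$ be a vector, independent of $A_N$, whose coordinates are i.i.d.\ with the law of $\xi$ conditioned on $|\xi|\le\tau$. The next lemma follows at once from \eqref{forms} if $P$ is symmetric. Its proof deals with the mean of $W$.

\begin{lem}\label{weak}
$W^TG^{[n]}W\to0$ in probability.
\end{lem}

\begin{proof}
Write $W=b\one+\tilde W$, where $b=\E W_1\to0$. By \eqref{moments}, the bounds \eqref{forms} apply to $\tilde W$ with $\lambda\to0$. It thus suffices to show that $s_n=b^2\one^TG^{[n]}\one\to0$ in probability. Pass to a subsequence along which, for every $d\ge0$, the law of $E/s_{N-d}$ converges on the Riemann sphere to some $\nu_d$. We must show that $\nu_d=\delta_\infty$.

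\emph{A row with no large entry.} The event that no off-diagonal entry of row $n$ exceeds $\tau$ in modulus has probability $N^{-o(1)}$. Given this event, the row is distributed as $W$, and the law of $A^{[n-1]}$ is unchanged. Put $s=s_{n-1}$, $G=G^{[n-1]}$ and
$$h=b\one^TG\tilde W-b,\qquad E'=z-A_{nn}+\tilde W^TG\tilde W+2b.$$
The Schur complement formula gives
$$s_n=s-\frac{(s+h)^2}{E'+s+2h}=\frac{sE'-h^2}{E'+s+2h}.$$
By \eqref{forms}, $E'=E+o_\P(1)$ and $|h|^2=o_\P(1)(1+|s|)$. Since $|sE|+|E+s|\ge c(1+|s|)$, the spherical distance between $E/s_n$ and $E/s+1$ tends to $0$ in probability. By Lemma \ref{plant},
\begin{equation}\label{shift}
\nu_d(B)=\nu_{d+1}(B-1)\qquad\text{for Borel sets }B\subset\C.
\end{equation}

\emph{A row with one huge entry.} The event that exactly one off-diagonal entry of row $n$ exceeds $N^{1/8}$ in modulus has probability $N^{-\alpha/8+o(1)}$, so Lemma \ref{plant} applies to it. Condition on this event. Up to an error $O(k/N)$ in the law of $s_n$, we may assume that this entry is $A_{n-1,n}$. The law of all the other entries is then changed by $o(1)$ in total variation.

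Let $X,X'$ consist of the first $n-2$ entries of the last two columns. With probability tending to one, they are unchanged by truncation at $\log N$. After this truncation, \eqref{forms} applies to $X-b\one$, to $X'-b\one$ and to their sum, with $\lambda\le(\log N)^C$. Fix $D<\infty$. On the event $|s_{n-2}|\le D$, the numbers $v^TG^{[n-2]}v'$ with $v,v'\in\{b\one,X,X'\}$ are therefore $O_\P((\log N)^C)$. The $2\times2$ Schur complement on the last two indices is thus dominated by its entries $A_{n-1,n}$, and its inverse is $O_\P(N^{-1/8})$. It follows that $s_n-s_{n-2}\to0$ in probability on this event. By Lemma \ref{plant},
\begin{equation}\label{dom}
\nu_d(B)\ge\nu_{d+2}(B)\qquad\text{for Borel sets }B\subset\C\setminus\{0\}.
\end{equation}

Let $B\subset\C\setminus2\mathbb Z$ be bounded. By \eqref{shift} and \eqref{dom}, $\nu_{d+2}(B-2j)$ is nondecreasing in $j$. It also tends to $0$ as $j\to\infty$, so it vanishes. The restrictions of $\nu_2$ and $\nu_3$ to $\C$ are thus both carried by $2\mathbb Z$. By \eqref{shift} they differ by a translation by $1$, so they are zero. Using \eqref{shift} again, $\nu_d=\delta_\infty$ for all $d$.
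\end{proof}

We now define
$$\phi_k(z)=\E\big[(A^{[N-k+1]}-i\e\Pi_k-z)^{-1}_{11}\big].$$

\begin{lem}\label{absorb}
For every fixed $k\ge1$, $\phi_{k+1}(z)-\phi_k(z)\to0$.
\end{lem}

\begin{proof}
Let $n=N-k+1$ and $G=G^{[n-1]}$. For $\Im v\le0$ put
$$\psi(v)=\E\big[(A^{[n-1]}-i\e\Pi_k+ve_{k+1}e_{k+1}^T-z)^{-1}_{11}\big].$$
This function is holomorphic near the closed lower half plane, where it is bounded by $1/\e$, and $\psi(-i\e)=\phi_{k+1}(z)$.

By \eqref{moments}, we can choose $\delta_N\to0$ so slowly that $N\P(x\le|\xi|\le x+\delta_N)\ge1/\log N$ for all $x\in[1,2]$ and large $N$. Consider the event that exactly one off-diagonal entry of row $n$ exceeds $\tau$ in modulus, and that its modulus lies in $[x,x+\delta_N]$. This event has probability $N^{-o(1)}$. By Lemma \ref{plant}, the conditional mean of $G^{[n]}_{11}$ is $\phi_k(z)+o(1)$, uniformly in $x$.

Under this conditioning, the off-diagonal part of the row is $X=W+x'e_j$, where $j$ is uniform and independent of $(W,G)$, and $|x'|=x+o(1)$. By Lemma \ref{weak} and \eqref{ward2}, the numbers $W^TGW$, $(GW)_1$ and $(GW)_j$ tend to $0$ in probability. Moreover $G_{jj}=O_\P(1)$, because $\bY(G)=O_\P(1)$, and $|G_{1j}|^2\le|G_{jj}|/\e$. Therefore
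$$G^{[n]}_{11}=G_{11}-\frac{(GX)_1^2}{z-A_{nn}+X^TGX}=G_{11}-\frac{x^2G_{1j}^2+o_\P(1)}{E+x^2G_{jj}+o_\P(1)}.$$
Without the error terms, the right side is the $(1,1)$ entry of the resolvent with the potential $x^2/E$ added at $j$. Both entries are bounded by $1/\e$. For $\theta<|E|/2$, the set of $x\in[1,2]$ with $|E+x^2G_{jj}|\le\theta$ has measure at most $C\theta/|E|$. Integrating over $x$, we conclude that
$$\int_1^2|\psi(x^2/E)-\phi_k(z)|\,dx\to0.$$
Finally, $\log|\frac\e2(\psi-\phi_k(z))|$ is subharmonic and nonpositive on the lower half plane. Its value at $-i\e$ is at most the Poisson integral of its boundary values over the interval with endpoints $1/E$ and $4/E$. By Jensen's inequality, this integral tends to $-\infty$.
\end{proof}

\begin{lem}\label{flat}
Let $z_M=E_N+iM/N$, with $M\ge\eta_0$ fixed. Then $\phi_1(z)-\phi_1(z_M)\to0$.
\end{lem}

\begin{proof}
Lemma \ref{absorb} applies both to $z$ and to $z_M$. It is thus enough to prove that $\limsup_N|\phi_k(z)-\phi_k(z_M)|\le C/\sqrt k$, with $C$ independent of $k$.

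Let $n=N-k+1$, and let $g(z)$ be the upper left $k\times k$ block of $(A^{[n]}-z)^{-1}$. By the resolvent identity and exchangeability, $\phi_k(z)=k^{-1}\E\tr\Theta(g(z))$, where $\Theta(g)=(1-i\e g)^{-1}g$. If $\Im g\ge0$, then $\|(1-i\e g)^{-1}\|\le1$. For two such matrices,
$$\Theta(g)-\Theta(g')=(1-i\e g)^{-1}(g-g')(1-i\e g')^{-1}=\frac i\e\big[(1-i\e g')^{-1}-(1-i\e g)^{-1}\big].$$
The trace of this difference is thus bounded by the trace norm of $g-g'$, and also by $2\e^{-1}\operatorname{rank}(g-g')$.

In the spectral decompositions of $g(z)$ and $g(z_M)$, delete the eigenvalues $\lambda$ of $A^{[n]}$ with $|\lambda-E_N|\le\sqrt k/N$. Since $A^{[n]}=(a_n/a_N)A_n$ and $a_n/a_N\to1$, \eqref{wegner} shows that their mean number is at most $C\sqrt k$. By exchangeability, the mean trace norm of the difference between the remaining sums is at most
$$\frac MN\,\frac kn\,\E\sum_{|\lambda-E_N|>\sqrt k/N}(\lambda-E_N)^{-2}\le CM\sqrt k,$$
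where we used \eqref{wegner} on dyadic intervals. Dividing by $k$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
We first remove $\e$ from Lemma \ref{flat}. Let $\tilde z\in\{z,z_M\}$ and $\Sigma=-1/(A_N-\tilde z)^{-1}_{11}$, so that
$$\E m_N(\tilde z)=-\E[\Sigma^{-1}],\qquad\phi_1(\tilde z)=-\E[(\Sigma+i\e)^{-1}].$$
Let $\Omega_0=\{\bY((H-z_M)^{-1})\in\Ca_{K_0}\}$. This event is invariant under permutations, and $\P(\Omega_0^c)\le Ce^{-cM}$ by \eqref{Ylaw}. Let $\Omega$ be the event that the resolvent at $z_M$ of the minor $(A_{jl})_{2\le j,l\le N}$ is $\delta$-regular. By \eqref{rank} and Lemma \ref{harnack}, there is a fixed $\delta$ such that $\Omega_0\subset\Omega$ for all large $M$.

Take $T=\exp\sqrt{M/\eta_0}$ and $\e=T^{-3}$. On $\Omega$, Theorem \ref{decay} gives $|\E_1e^{it\Sigma}|\le Ct^{-2}$ for $T\le t\le N\log^2N$, with $C$ independent of $M$. Hence, on $\Omega$,
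$$\big|\E_1[\Sigma^{-1}-(\Sigma+i\e)^{-1}]\big|\le\int_0^\infty(1-e^{-\e t})\,|\E_1e^{it\Sigma}|\,dt\le\frac CT+o(1).$$
The complement of $\Omega$ contributes at most $CT^3e^{-cM}$ to $\phi_1(\tilde z)$. By \eqref{wegner} on dyadic intervals, $\E[(\Im m_N(\tilde z))^2]$ is bounded uniformly in $M$. Positivity and exchangeability then give
$$\E[\Im(-\Sigma^{-1})1_{\Omega^c}]\le\E[\Im m_N(\tilde z)1_{\Omega_0^c}]\le Ce^{-cM/2}.$$
All these errors vanish when $N\to\infty$ and then $M\to\infty$. In the same limit, $\E\Im m_N(z_M)\to\pi\rho_\alpha(E)$ by Theorem \ref{main2} and the second moment bound. Lemma \ref{flat} therefore shows that $\E\Im m_N(z)\to\pi\rho_\alpha(E)$.

Since $\eta_0$ and the sequence $E_N\to E$ were arbitrary, $\E\Im m_N(E_N+w/N)\to\pi\rho_\alpha(E)$ whenever $\Im w>0$. These are the Poisson integrals of the measures $B\mapsto N\E[\mun(E_N+B/N)]$. By uniqueness in the Herglotz representation, these measures converge vaguely to $\rho_\alpha(E)\,dx$. A subsequence argument gives the theorem for $\ell/N\le|I|\le2\ell/N$. Any longer interval is a disjoint union of such intervals.
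\end{proof}

\section{Appendix: Fourier transforms of heavy tailed quadratic forms}

The following estimate is what replaces a smoothness assumption on $P$. The smoothing comes from the many entries of a row that are small but still much larger than $1/a_N$. Theorems \ref{main} and \ref{main2} use only the case $\tilde\eta=\eta$.

\begin{theo}\label{decay}
For each $\delta\in]0,1[$ there are $M_0$ and $C$, depending only on $\delta$ and $P$, with the following property. Let $B$ be a deterministic real symmetric matrix of size $n\le N$. Assume that $N\eta\ge M_0$ and that $G=(B-E-i\eta)^{-1}$ is $\delta$-regular. Let $X_j=\xi_j-b$, where the $\xi_j$ are independent copies of $\xi$ and $b\in\R$. Then, for $3\le t\le N\log^2N$ and $\eta/\log^2t\le\tilde\eta\le\eta$, the matrix $\tilde G=(B-E-i\tilde\eta)^{-1}$ satisfies
$$\big|\E\,e^{itX^T\tilde GX}\big|\le Ct^{-2}.$$
\end{theo}

We may assume that $t$, and hence $N$, is large. Fix $0<\kappa<\min(\frac\alpha3,\frac1\alpha-\frac12)$, and put $\omega_j=\sqrt t\,\xi_j$. We start with a single coordinate.

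\begin{lem}\label{onecoord}
There is $c_0>0$ such that, for large $t\le N\log^2N$, the law of $\omega_1$ dominates $t^\kappa N^{-1}\varpi$, where $\varpi$ is a probability measure on $]-1,1[$ satisfying
$$\Big|\int e^{i(dx^2+vx)}\varpi(dx)\Big|\le1-\frac{c_0}{\log t}\min(1,d^2+v^2)$$
for all real $d,v$ with $|d|+|v|\le t^\kappa/2$.
\end{lem}

\begin{proof}
For $s=2^{-l}\in[t^{-\kappa},1]$, let $\varpi_s$ be the law of $\omega_1$ conditioned on $s/2\le|\omega_1|<s$. Let $\varpi$ be the average of these $O(\log t)$ measures. By the choice of $\kappa$, $sa_N/\sqrt t\to\infty$ uniformly in $s$ and $N$ as $t\to\infty$. By \eqref{tail} and Potter's bounds \cite[Theorem 1.5.6]{BGT}, each conditioning event has probability at least
$$c\,\P(|x_{11}|\ge a_N/\sqrt t)\ge t^\kappa/N.$$
These events are disjoint, which proves the domination.

Let $sV$ have law $\varpi_s$. By \eqref{tail}, as $t\to\infty$, the law of $|V|$ tends to the law with density proportional to $x^{-\alpha-1}$ on $[1/2,1]$. So every limit point of the law of $V$ is without atoms. By compactness, for large $t$,
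$$\operatorname{Var}(d'V^2+v'V)\ge c\,(d'^2+v'^2)\qquad\text{for all real }d',v'.$$
Given $d$ and $v$, choose the largest admissible $s$ with $|d|s^2+|v|s\le1$. It satisfies $|d|s^2+|v|s\ge\min(1/4,|d|+|v|)$. A real random variable $Z$ with $|Z|\le1$ satisfies $|\E e^{iZ}|\le1-\frac14\operatorname{Var}Z$. We apply this to $Z=ds^2V^2+vsV$ and bound the contributions of the other scales by $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
Set
$$M=N\eta,\qquad\Lambda=\log^2t,\qquad K=\log^3t,\qquad\theta=t^{-\kappa/8},\qquad r=\lceil24/\kappa\rceil,$$
so that $\theta^r\le t^{-3}$. Put $\Xi=\sqrt tX$. For $x\in\R^n$ let $w(x)=\sqrt\eta\,Gx$. We regard $\mathcal V=w(\R^n)\subset\C^n$ as a real Euclidean space of dimension $n$, with scalar product $\langle v,v'\rangle=\Re(v^*v')$. Define a complex valued quadratic form $Q$ on $\mathcal V$ by
\begin{equation}\label{split}
x^T\tilde Gx=\Re(x^TGx)+Q(w(x)).
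\end{equation}
For real $\lambda$ we have
$$\Big|\frac1{\lambda-i\tilde\eta}-\frac\lambda{\lambda^2+\eta^2}\Big|\le\frac\eta{\tilde\eta}\,\frac\eta{\lambda^2+\eta^2},\qquad
\frac{\tilde\eta}{\lambda^2+\tilde\eta^2}\ge\frac{\tilde\eta}\eta\,\frac\eta{\lambda^2+\eta^2}.$$
The spectral theorem therefore gives
\begin{equation}\label{Qbounds}
|Q(v)|\le\Lambda|v|^2,\qquad\Im Q(v)\ge|v|^2/\Lambda\qquad(v\in\mathcal V).
\end{equation}
Let $J=\{j:\delta\le|G_{jj}|\le1/\delta\}$ and $w_j=w(e_j)$, so that $|w_j|^2=\Im G_{jj}$. Let $\sigma_1\ge\sigma_2\ge\cdots$ be the eigenvalues of the operator $N^{-1}\sum_{j\in J}w_j\otimes w_j$ on $\mathcal V$. Since $\|w\|^2\le1/\eta$, we have $\sigma_1\le1/M$.

\medskip\noindent\emph{Case 1: $\sum_{l>r}\sigma_l\ge\theta^4$.} Here the imaginary part of the form is enough. Let $g$ be a centered Gaussian vector of $\mathcal V$ whose covariance is $2/\Lambda$ times the identity, and put $g_j=\langle g,w_j\rangle$. Let $\chi$ be the characteristic function of $\omega_1$. By \eqref{Qbounds},
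$$|\E e^{i\Xi^T\tilde G\Xi}|\le\E e^{-|w(\Xi)|^2/\Lambda}=\E e^{i\langle g,w(\Xi)\rangle}\le\E\prod_{j\in J}|\chi(g_j)|.$$
With $\lambda=c_0t^\kappa/\log t$, Lemma \ref{onecoord} gives $|\chi(v)|\le\exp\{-\lambda N^{-1}v^21_{|v|\le1}\}$. For $j\in J$ the variance of $g_j$ is at most $2/(\delta\Lambda)$. By Markov's inequality, $\lambda N^{-1}\sum_{j\in J}g_j^21_{|g_j|>1}\le1$ except with probability $t^{-2}$. The last expectation is therefore at most
$$t^{-2}+e\,\E\exp\Big\{-\frac\lambda N\sum_{j\in J}g_j^2\Big\}=t^{-2}+e\prod_l(1+4\lambda\sigma_l/\Lambda)^{-1/2}.$$
The sum of $\sigma_{l_1}\cdots\sigma_{l_r}$ over ordered $r$-tuples of distinct indices is at least $\theta^{4r}$. Hence
$$\prod_l(1+4\lambda\sigma_l/\Lambda)\ge(4\lambda\theta^4/\Lambda)^r/r!\ge t^4,$$
which settles this case.

\medskip\noindent\emph{Case 2: $\sum_{l>r}\sigma_l<\theta^4$.} Here the form is close to a diagonal form plus a form of bounded rank, and the decay will come from the diagonal.

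\smallskip\noindent\emph{Step 1: decomposition of $G$.} Let $f_1,\dots,f_r$ be orthonormal eigenvectors for $\sigma_1,\dots,\sigma_r$. Write $w_j=\sum_ap_j(a)f_a+q_j$, with $p_j\in\R^r$ and $q_j$ orthogonal to the $f_a$. Then $\sum_{j\in J}|q_j|^2<\theta^4N$. Put
$$u_k=\eta^{-1/2}(\Re f_a(k))_{a\le r}\in\R^r,\qquad R_{kj}=\eta^{-1/2}\Re q_j(k),$$
so that
\begin{equation}\label{decomp}
\Re G_{kj}=u_k\cdot p_j+R_{kj}.
\end{equation}
Since $M\ge1$, we have
$$\sum_{j\in J}(|u_j|^2+|w_j|^2)\le\Big(\frac{2r}M+\theta^4\Big)N,\qquad\sum_{j\in J}\sum_kR_{kj}^2\le\theta^4N^2.$$
Call a pair of distinct indices $\{j,k\}\subset J$ \emph{bad} if $\max(|R_{jk}|,|R_{kj}|)>\theta$. There are at most $\theta^2N^2$ bad pairs. Let $J'$ be the set of $j\in J$ which lie in at most $\theta N$ bad pairs and satisfy
$$|q_j|\le\theta,\qquad|u_j|^2+|w_j|^2\le\delta/4.$$
By Markov's inequality, $|J'|\ge\delta N/2$ if $M_0$ and $t$ are large. For $j\in J'$ we have $\Im G_{jj}\le\delta/4$ and $|u_j\cdot p_j|\le\delta/8$. Hence, by \eqref{decomp},
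\begin{equation}\label{diag}
\delta/2\le|R_{jj}|\le2/\delta\qquad(j\in J').
\end{equation}

\smallskip\noindent\emph{Step 2: choice of the coordinates to be integrated.} Let $S=\{j\in J':|\omega_j|<1\}$. Since $\P(|\omega_1|<1)\to1$, we have $|S|\ge\delta N/4$ except with probability $e^{-cN}=O(t^{-2})$. Condition on such an $S$ and on $(\omega_j)_{j\notin S}$.

The remaining $\omega_j$ are i.i.d. By Lemma \ref{onecoord}, their law can be written as $(1-K/N)\varpi'+(K/N)\varpi$, where $\varpi'$ is a probability measure on $]-1,1[$. We realize them using independent variables $\omega'_j$ of law $\varpi'$ and $\zeta_j$ of law $\varpi$, together with an independent set $F\subset S$ containing each index independently with probability $K/N$. Namely, $\omega_j=\zeta_j$ for $j\in F$, and $\omega_j=\omega'_j$ otherwise. Condition also on the $\omega'_j$. Then
$$\Xi=\Xi^0+Z,\qquad Z_j=(\zeta_j-\omega'_j)1_{j\in F},\qquad|Z_j|\le2,$$
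where $\Xi^0$ is deterministic.

By Chernoff's bound, $|F|\le2K$ except with probability $e^{-cK}$, and then $|w(Z)|\le2K$. If $|w(\Xi^0)|>3K$, it follows from \eqref{Qbounds} that $|e^{i\Xi^T\tilde G\Xi}|\le e^{-K^2/\Lambda}$ on this event, and we are done. So assume that $|w(\Xi^0)|\le3K$, and put $v=G\Xi^0$. Then $|v|^2\le9K^2N$, so the set $S'=\{j\in S:|v_j|\le K^2\}$ has at least $\delta N/8$ elements.

We claim that, except with probability $O(t^{-2})$,
\begin{enumerate}
\item[(a)] $|F|\le2K$ and $|F\cap S'|\ge\delta K/16$;
\item[(b)] at most $2r$ indices belong to a bad pair contained in $F$.
\end{enumerate}
Property (a) is Chernoff's bound. If (b) fails, the graph of bad pairs in $F$ contains a forest with $r$ edges and no isolated vertex. Such a forest has $l\le r$ components and $r+l$ vertices. Each isomorphism type has at most $N^l(\theta N)^r$ copies in the graph of bad pairs of $J'$, and each copy lies in $F$ with probability at most $(K/N)^{r+l}$. So (b) fails with probability $O(K^{2r}\theta^r)=O(t^{-2})$.

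We now fix $F$ satisfying (a) and (b). Only the variables $(\zeta_j)_{j\in F}$ remain random.

\smallskip\noindent\emph{Step 3: removal of the small terms.} Put $(U,U')=\sum_jZ_j(u_j,p_j)\in\R^{2r}$. This vector has norm at most $2K$. For $(x,x')\in\R^{2r}$ define
$$h(x,x')=\exp\Big\{ix\cdot x'+iQ\Big(w(\Xi^0)+\sum_ax'_af_a\Big)\Big\},$$
so that $|h|\le1$. By \eqref{split} and \eqref{decomp},
$$e^{i\Xi^T\tilde G\Xi}=\Psi_0\,e^{iD}\,h(U,U')\prod_{j\in F}e^{i(R_{jj}Z_j^2+2\Re(v_j)Z_j)}.$$
Here $\Psi_0$ has modulus one. It collects the constant $\Re((\Xi^0)^TG\Xi^0)$ and the terms $R_{kj}Z_jZ_k$ of the bad pairs, so it depends on at most $2r$ variables. The polynomial $D$ collects the terms $R_{kj}Z_jZ_k$ of the other pairs, and the terms of $Q(w(\Xi))$ that contain some $q_j$. By \eqref{Qbounds}, $D$ has $O(K)$ linear coefficients of size $O(\Lambda K\theta)$ and $O(K^2)$ quadratic coefficients of size $O(\Lambda\theta)$. The sup norms of its monomials thus add up to $O(K^3\theta)$.

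Replacing $e^{iD}$ by $\sum_{l<r}(iD)^l/l!$ costs $O((K^3\theta)^r)=O(t^{-2})$. This Taylor polynomial is a sum of monomials in at most $2r$ variables each, and the sum of their sup norms is bounded. It is therefore enough to prove that
\begin{equation}\label{last}
\E\Big[\Psi\,h(U,U')\prod_{j\in F}e^{i(R_{jj}Z_j^2+2\Re(v_j)Z_j)}\Big]=O(t^{-2}),
\end{equation}
uniformly over the functions $\Psi$ of at most $4r$ variables with $|\Psi|\le1$.

\smallskip\noindent\emph{Step 4: removal of the part of bounded rank.} Fix a smooth compactly supported function on $\R^{2r}$ equal to $1$ on the ball of radius $2$. Dilate it by $K$ and multiply $h$ by the result. This does not change $h(U,U')$. By \eqref{Qbounds}, the derivatives of order $l$ of the product are $O(K^{2l})$. Hence
$$h(U,U')=\int_{\R^{2r}}e^{i\nu\cdot(U,U')}\hat h(\nu)\,d\nu,\qquad|\hat h(\nu)|\le C_lK^{2r+2l}(1+|\nu|)^{-l}\quad\text{for all }l.$$
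In particular $\int|\hat h|\le K^C$. Taking $l$ large, we also see that the frequencies $|\nu|>t^{\kappa/2}$ contribute $O(t^{-2})$ to \eqref{last}.

For fixed $\nu$ with $|\nu|\le t^{\kappa/2}$, the expectation factorizes over the variables on which $\Psi$ does not depend. For such a variable with $j\in F\cap S'$, the phase is $R_{jj}\zeta_j^2+v'_j\zeta_j$ plus a constant, where $v'_j$ is real and $|v'_j|\le2K^2+4/\delta+t^{\kappa/2}$. By \eqref{diag} and Lemma \ref{onecoord}, the corresponding factor has modulus at most $1-c_0\delta^2/(4\log t)$. There are at least $\delta K/16-4r$ such factors, so their product is at most $e^{-c\log^2t}$. Integrating over $\nu$ proves \eqref{last}, and the theorem.
\end{proof}

\end{document}
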